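\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,latexsym}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{The Sextic Theta Function and Cubic Gauss Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Chinta, Friedberg and Hoffstein on the Fourier coefficients of the theta function on the six fold cover of $SL_2$, over any number field $F$ which contains the cube roots of unity. More generally, for every $a\in F^*$ we express the coefficients indexed by $am^2$ in terms of the cubic Gauss sums of $F(\sqrt a)$. We also show that every square class carries a nonzero coefficient.
\end{abstract}

\maketitle

\section{introduction}
Let $F$ be a number field containing the cube roots of unity, and let $\psi$ be a nontrivial character of $F\backslash{\bf A}$. The Fourier coefficients of the Theta representation of an $n$ fold cover of $SL_2({\bf A})$ are residues of Dirichlet series formed with $n$-th order Gauss sums. For $n=3$ they were found by Patterson \cite{P}. For $n>3$ the Hecke relations of \cite{K-P} do not determine them. When $n=6$, these relations leave open the coefficients $\tau(p)$ and $\tau(p^2)$, where $p$ is a prime. Chinta, Friedberg and Hoffstein \cite{C-F-H} conjectured that
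\begin{equation}\label{cfh}
\sum_m\frac{\tau(m^2)}{{\bf N}(m)^s}=\zeta(3s-\tfrac12)\left(\sum_c\frac{G(c)}{{\bf N}(c)^s}\right)^2
\end{equation}
Here $G(c)$ is a normalized cubic Gauss sum, $\tau(1)=1$, and the bad primes are suppressed. By \cite{P}, the zeta function times one of the two sums on the right is the Mellin transform of a cubic theta function. Thus \eqref{cfh} links two different covers.

The conjecture was verified for rational function fields in \cite{C-F-H}, and studied numerically in \cite{B-H}. The closest earlier work is that of Friedberg and Ginzburg \cite{F-G1}. They constructed a descent from the Theta representation of the cubic cover of $Sp_4$ to the sextic cover of $SL_2$. They proved the relations predicted by \eqref{cfh} for this descent, at primes close to one at the bad places, and they showed that the descent has a nonzero projection to the Theta representation. This does not imply \eqref{cfh}, because the descent may also contain cusp forms.

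In this paper we prove the conjecture, and we extend it from the squares to every square class. The descent, and the idea of computing it by root exchange, are taken from \cite{F-G1}. We add two arguments. The first separates the theta function from the cusp forms. Its input is the holomorphy of the standard $L$ function of a cuspidal representation of a cover of $GL_2$, which is a case of the main result of Ginzburg \cite{G}, completing the work of Bump and Friedberg \cite{B-F}. The second replaces the global root exchange, which is available only for the class of squares, by the action of the norm one torus of a quadratic extension. Neither argument needs a local computation at a bad place.

To state the result, let $(\ ,\ )_6$ be the sextic Hilbert symbol, and put $(\ ,\ )_2=(\ ,\ )_6^3$ and $(\ ,\ )_3=(\ ,\ )_6^4$. Thus $(\ ,\ )_6=(\ ,\ )_2(\ ,\ )_3$. Let $\gamma(t)$ be the Weil index of $\psi(tx^2)$ divided by that of $\psi(x^2)$. Fix $a\in F^*$. Let $E=F[x]/(x^2-a)$, with conjugation $C\mapsto\overline C$ and norm one torus $E^1$. Let $S$ be a finite set of places, containing the infinite ones, outside of which $6a$ is a unit and $\psi$ is unramified. We assume that the rings of $S$-integers $O_S\subset F$ and $O_{E,S}\subset E$ are principal. A subscript $S$ indicates a product over the places in $S$, a superscript $S$ indicates a product over the other places, and ${\bf N}(c)=|c|_S$. For $b,c\in O_S$ with $c\ne0$, define
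$$g_n(b,c)=\prod_{\nu\notin S}g_{n,\nu}(b,c)\qquad\quad g_{n,\nu}(b,c)=\sum_{y\in(O_\nu/c)^*}(c,y)_{n,\nu}\,\psi_\nu(-by/c)$$
Put $G(c)={\bf N}(c)^{-1/2}g_3(4a,c)$. Let $G_E(C)$ be the same normalized sum formed over $E$, with the character $\psi\circ\text{tr}$. If $E=F\times F$, then $G_E(c_1,c_2)=G(c_1)G(c_2)$.

Let $\mathcal M$ be the finite dimensional space of functions $\Psi$ on $F_S^*$ such that $\Psi(uc)=(c,u)_{3,S}\Psi(c)$ for all $u\in O_S^*F_S^{*3}$. The coefficients of the sextic theta function are
\begin{equation}\label{tau}
\tau(b,\Psi)={\bf N}(b)^{1/12}\ \underset{s=7/6}{\text{Res}}\ \sum_{c}g_6(b,c)\gamma_S(c)^{-1}\Psi(c){\bf N}(c)^{-s}
\end{equation}
Here $b\ne0$, and $c$ runs over the nonzero elements of $O_S$ modulo units. Set $\Psi_m(c)=(m,c)_{3,S}\Psi(c/m)$. This function lies in $\mathcal M$, and it equals $\Psi$ when $m$ is a cube in $F_S$.

\begin{theorem}\label{main}
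For every $\Psi\in\mathcal M$ there is a function $\Phi$ on the finite group $E^1(F_S)/E^1(F_S)^3$ such that, for all nonzero $m\in O_S$,
\begin{equation}\label{mainid}
\tau(am^2,\Psi_m)=\sum_{C\overline Ce^3=m}{\bf N}(e)^{1/2}\,G_E(C)\,\Phi(C/\overline C)
\end{equation}
The sum is over the pairs of ideals $(C)\subset O_{E,S}$ and $(e)\subset O_S$ with $(C\overline Ce^3)=(m)$. The generators are chosen so that $C\overline Ce^3=m$, and the terms do not depend on this choice.
\end{theorem}

Such generators exist, since a unit $u$ of $O_S$ is the norm of $u^2$ times $u^{-3}$. Taking $m=1$ gives $\Phi(1)=\tau(a,\Psi)$. The identity is not trivial for any $a$, because of

\begin{theorem}\label{nonzero}
Let $a\in F^*$. If $S$ is large enough, then $\tau(a,\Psi)\ne0$ for some $\Psi\in\mathcal M$.
\end{theorem}

Summing \eqref{mainid} against $\overline{\Psi'(m)}$, where $\Psi'\in\mathcal M$, we obtain for $\text{Re}(s)$ large
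\begin{equation}\label{series}
\sum_m\frac{\tau(am^2,\Psi_m)\overline{\Psi'(m)}}{{\bf N}(m)^s}=\zeta^S(3s-\tfrac12)\sum_C\frac{G_E(C)\Phi(C/\overline C)\overline{\Psi'(C\overline C)}}{{\bf N}(C\overline C)^s}
\end{equation}
The last sum is Kubota's series of cubic Gauss sums over $E$. For $a=1$, identity \eqref{series} is the conjecture \eqref{cfh}, with the bad places accounted for by functions on a finite group. In particular, if the prime $p$ is a cube in $F_S$, then
$$\tau(p^2,\Psi)=2G(p)\,\tau(1,\Psi)$$
Over ${\bf Q}(\sqrt{-3})$ this applies to every prime $p\equiv1\pmod{18}$.

We do not compute the function $\Phi$. Theorem \ref{main} reduces all the coefficients in a square class to finitely many constants, but it does not evaluate $\tau(a,\Psi)$ for square free $a$.

\section{Theta representations}\label{theta}
For the facts recalled here see \cite{K-P} and \cite{M-W}. Let $H=SL_2$, and for $n=2,3,6$ let $H^{(n)}$ be its $n$ fold cover. Let $x(r)$ and $x^-(r)$ be the canonical lifts of the upper and lower unipotent matrices, and let $V=\{x(r)\}$. Put $w(t)=x(t)x^-(-1/t)x(t)$, $w=w(1)$ and $h(t)=w(t)w^{-1}$. Then
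\begin{equation}\label{rel}
h(t)h(u)=(t,u)_nh(tu)\qquad wh(t)w^{-1}=h(t^{-1})\qquad wx(r)=h(-r)^{-1}x(-r)x^-(1/r)
\end{equation}
A product of genuine functions on $H^{(2)}$ and on $H^{(3)}$ is a genuine function on $H^{(6)}$. The Weil representation $\omega$ of $H^{(2)}$ acts on Schwartz functions by
$$\omega(x(r))\phi(y)=\psi(ry^2)\phi(y)\qquad\quad\omega(h(t))\phi(y)=|t|^{1/2}\gamma(t)\phi(ty)$$
Since $-1$ is a cube, we have $(-1,t)_3=(t,t)_3=1$. We use this without comment.

Locally, the torus of $H^{(3)}$ has a unique irreducible genuine representation $\sigma_3$ on which all $h(t^3)$ act trivially. Put $\sigma_6=\gamma\sigma_3$. For $n=3,6$, let $I_n(s)$ be the space of smooth genuine functions with
$$f(h(t)x(r)g)=|t|^{1+s}\sigma_n(h(t))f(g)$$
Let $\Theta_\nu^{(n)}\subset I_n(-1/n)$ be the image of the intertwining operator $M$ on $I_n(1/n)$. It is irreducible. For $b\ne0$ put
$$J_b(f)=\int f(wx(r))\psi(-br)dr$$
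At a finite place, $J_b$ identifies the $(V,\psi(b\,\cdot))$ coinvariants of $I_n(s)$ with the space of $\sigma_n$.

Let $\nu\notin S$. We write $O$, $\varpi$ and $q$ for the ring of integers, a uniformizer and the order of the residue field. Let $K$ be the group generated by $x(O)$ and $x^-(O)$. Let $f_0$ be the $K$ fixed vector of $I_n(s)$, and let $\xi_0=f_0(1)$. For $s=-1/n$ the vector $f_0$ generates $\Theta^{(n)}_\nu$. It follows from \eqref{rel} that for nonzero $b\in O$,
\begin{equation}\label{jac}
J_b(f_0)=\sum_{k\ge0}q^{-k(1+s)}g_{n,\nu}(b,\varpi^k)\,\sigma_n(h(\varpi^k))\xi_0
\end{equation}

Globally, $\sigma_3$ is realized on the genuine functions on the adelic torus which are left invariant under $h(t)$ for $t\in F^*{\bf A}^{*3}$. The residues at $s=1/n$ of the Eisenstein series attached to $I_n(s)$ form the square integrable representation $\Theta^{(n)}=\otimes\Theta_\nu^{(n)}$. We work with smooth vectors, and write
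$$W_b(\theta)=\int\limits_{F\backslash{\bf A}}\theta(x(r))\psi(-br)dr$$
A vector $\xi$ of $\sigma_3$ which is unramified outside $S$ determines the function $\Psi(c)=\xi(h(1/c)_S)$. This identifies $\otimes_{\nu\in S}\sigma_{3,\nu}$ with $\mathcal M$, and under this identification $\sigma_3(h(m))$ takes $\Psi$ to $\Psi_m$.

Let $\theta\in\Theta^{(6)}$ be the residue attached to $f_S\otimes f_0^S$. By \eqref{jac}, we have $W_b(\theta)={\bf N}(b)^{-1/12}\tau(b,J_b(f_S))$. Since $h(m)$ is rational, $W_a(h(m)^S\theta)=W_{am^2}(h(m)_S^{-1}\theta)$. Also, by \eqref{rel},
$$J_{am^2}(h(m)^{-1}f_S)={\bf N}(m)^{-5/6}\gamma_S(m)^{-1}\sigma_3(h(m))J_a(f_S)$$
Hence, if $J_a(f_S)=\Psi$, then
\begin{equation}\label{dict}
\gamma_S(m){\bf N}(m)W_a(h(m)^S\theta)={\bf N}(a)^{-1/12}\tau(am^2,\Psi_m)
\end{equation}
Every $\Psi\in\mathcal M$ arises in this way.

We also need the residual spectrum. If $\sigma_n$ is twisted by a unitary Hecke character $\chi$, the unramified part of the intertwining operator is $L^S(ns,\chi^n)/L^S(ns+1,\chi^n)$. So the residual spectrum comes from $s=1/n$ and $\chi^n=1$. For $n=3$ it consists of $\Theta^{(3)}$ alone. For $n=6$, the representation $\Theta^{(6)}$ is the only constituent whose constant term lies in $I_6(-1/6)$. At a place $\nu\notin S$ there is a self adjoint Hecke operator $\mathcal T$ with eigenvalue $q^{3s}+q^{-3s}$ on $f_0\in I_n(s)$. On the continuous spectrum its values lie in $[-2,2]$. Therefore a square integrable eigenfunction of $\mathcal T$, which has eigenvalue larger than two and is orthogonal to the cusp forms, is residual.

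\subsection{A local computation}\label{loc}
Let $\nu\notin S$. Let $\pi$ be a smooth genuine representation of a cover of $H(F_\nu)$ whose cocycle $c(t,u)$ is a nontrivial power of $(t,u)_6$. Denote by $p_b$ the projection to the $(V,\psi(b\,\cdot))$ coinvariants, so that $p_0$ is the projection to the Jacquet module. Let $\pi^\flat$ be the space of vectors fixed by $x^-(\varpi O)$ and by $h(1+\varpi O)$. The following Lemma is a form of the Hecke relations of \cite{K-P}. The first part is the usual argument of Borel and Casselman.

\begin{lemma}\label{iwa}
{\rm 1)} If $f\in\pi^\flat$ and $p_0(f)=0$, then $p_b(f)=0$ for all $b\in O$. If $f$ is moreover $K$ fixed, then $f=0$.

{\rm 2)} Let $f$ be $K$ fixed. Then the vector
$$f^*=h(\varpi)^{-1}f+\sum_{y\in(O/\varpi)^*}c(-y,\varpi)\,x(y/\varpi)f$$
lies in $\pi^\flat$, and $p_0(f^*)=p_0(h(\varpi)^{-1}f)$. For a unit $b$ we have
$$p_b(f^*)=\sum_{y}c(-y,\varpi)\psi(by/\varpi)\ p_b(f)$$
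\end{lemma}
\begin{proof}
The average $f'$ of $f$ over $x(O)$ is fixed by the pro-$p$ Iwahori subgroup $I$, and $p_b(f')=p_b(f)$ for $b\in O$. Let $\mathcal U$ be the operator $\int_Ox(r)h(\varpi)dr$ on $\pi^I$. If $p_0(f')=0$, then $\mathcal U^jf'=0$ for large $j$. Up to a nonzero scalar, $\mathcal U$ is the product of the Hecke operators attached to the Weyl elements of the two maximal compact subgroups containing $I$. The cover splits over both subgroups. So each of these operators lies in the Hecke algebra of $SL_2({\bf F}_q)$ relative to its unipotent subgroup, where it is invertible. Hence $f'=0$, and 1) follows.

The vector $h(\varpi)^{-1}f$ is fixed by $x^-(\varpi^2O)$. Therefore $\sum_{r\in O/\varpi}x^-(\varpi r)h(\varpi)^{-1}f$ lies in $\pi^\flat$. For a unit $r=1/y$, use $x^-(z)=x(1/z)h(-1/z)wx(1/z)$ and \eqref{rel} to get
$$x^-(\varpi r)h(\varpi)^{-1}f=x(y/\varpi)h(-y/\varpi)h(1/\varpi)^{-1}f=c(-y,\varpi)x(y/\varpi)f$$
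So this sum is $f^*$. The formula for $p_0$ holds because $c(\cdot,\varpi)$ is nontrivial on the units. The formula for $p_b$ holds because $h(\varpi)^{-1}f$ is fixed by $x(\varpi^{-2}O)$.
\end{proof}

In local statements, $G(c)$ stands for $|c|^{1/2}g_{3,\nu}(4a,c)$. It equals one if $c$ is a unit, and it vanishes if $c\in\varpi^2O$. For a unit $u$ we have $G(cu)=(c,u)_3G(c)$.

\begin{corollary}\label{hecke}
For $f_0\in\Theta^{(6)}_\nu$ put $P(t)=|t|^{1/2}\gamma(t)^{-1}p_a(h(t)f_0)$. Then $P(\varpi^{k+3})=q^{-4}P(\varpi^k)$ for $k\ge0$, and
$$P(\varpi^2)=(\varpi,a)_2\,q^{-3}G(\varpi)^2P(1)$$
If $a$ is not a square in $F_\nu$, then $P(\varpi)=0$.
\end{corollary}
\begin{proof}
The operators $h'(t)=\gamma(t)^{-1}h(t)$ multiply according to the cubic symbol, and $h'(\varpi^3)$ acts on the Jacquet module by $q^{-5/2}$. So the first assertion follows from Lemma \ref{iwa}. Similarly, $h'(\varpi^2)f_0$ and $q^{-5/2}\gamma(\varpi)f_0^*$ have the same image under $p_0$, and hence under $p_a$.

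Put $\chi=(\varpi,\cdot)_3$, $\rho=(\varpi,\cdot)_2$ and $g(\eta)=\sum_y\eta(y)\psi(-ay/\varpi)$. We have shown that $P(\varpi^2)=q^{-7/2}\gamma(\varpi)g(\chi^2\rho)P(1)$. The Hasse--Davenport product relation gives
$$g(\chi^2\rho)=\chi(4)q^{-1}g(\chi)^2g(\rho)=G(\varpi)^2g(\rho)$$
Since $\gamma(\varpi)=q^{-1/2}\sum_y\rho(y)\psi(y/\varpi)$, we have $\gamma(\varpi)g(\rho)=\rho(a)q^{1/2}$. This gives $P(\varpi^2)$.

Finally, take $b=a\varpi^2$ and $s=-1/6$ in \eqref{jac}. Only $k=0$ and $k=3$ contribute, and $J_b(f_0)=(1+\rho(a))\xi_0$. If $\rho(a)=-1$, then $p_b(f_0)=0$ by the exactness of coinvariants. This is equivalent to $P(\varpi)=0$.
\end{proof}

\subsection{On cuspidal theta functions}
The next Proposition is what allows us to remove the cusp forms from the descent. For the corresponding statements on covers of general linear groups, see \cite{Fl} and \cite{F-G2}.

\begin{proposition}\label{nocusp}
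No space of cusp forms on $H^{(6)}({\bf A})$ is isomorphic to $\Theta^{(6)}$.
\end{proposition}
\begin{proof}
Suppose that $\pi$ is such a space. Let $\alpha,\beta$ be the simple roots of $SL_3$. Identify $H^{(6)}$ with the subgroup of $SL_3^{(6)}$ attached to $\alpha$, and let $L\cong GL_2$ be the Levi subgroup containing $H$. Put $z(t)=h_\alpha(t)h_\beta(t^2)$. These elements lie over the center of $L$, and they commute with $H^{(6)}$. They satisfy $z(t)z(u)=(t,u)_2z(tu)$ and $z(-1)=h(-1)$. At every place, $h(-1)$ acts on $\pi$ by $\gamma(-1)$.

Let $L^+({\bf A})$ be the group of elements whose determinant is a square, and let $L^+(F)=L(F)\cap L^+({\bf A})$. By the above, the formula $\theta(z(t)g)=\gamma(t)\theta(g)$ extends each $\theta\in\pi$ to a genuine function on the cover of $L^+({\bf A})$, which is left invariant under $L^+(F)$. For a genuine test function $\eta$ on $L^{(6)}({\bf A})$, put
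$$\theta_\eta(g)=\sum_{\delta\in L^+(F)\backslash L(F)}\ \int\limits_{L^+({\bf A})}\theta(l)\eta(l^{-1}\delta g)dl$$
The group $F^*/F^{*2}$ is discrete and cocompact in ${\bf A}^*/{\bf A}^{*2}$. So the number of nonzero terms is bounded, and $\theta_\eta(1)\ne0$ for suitable $\theta$ and for $\eta$ of small support. Taking the representatives $\delta$ to be diagonal, we see that $\theta_\eta$ is cuspidal.

We obtain a unitary irreducible cuspidal representation $\Pi$ of $L^{(6)}({\bf A})$, which is a quotient of the representation induced from $\gamma\otimes\pi$. At almost all places, $\Pi_\nu$ is therefore the unramified constituent of a principal series whose character takes the value $|t|$ at $h_\alpha(t^6)$, and the value $|t|^{-1/2}$ at $h_\beta(t^6)=h_\alpha(t^3)^{-1}z(t^3)$. Thus, for a large finite set $S'$,
$$L^{S'}(s,\Pi)=\zeta^{S'}(s-\tfrac12)\zeta^{S'}(s+\tfrac12)$$
This has a pole at $s=3/2$, in contradiction with \cite[Theorem 1]{G}, by which the partial standard $L$ function of a cuspidal representation of $GL_r^{(n)}({\bf A})$ is holomorphic when $r\ne n$.

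The contradiction can also be seen directly. The global intertwining operator on $SL_3^{(6)}$ attached to $\Pi$ is $L^{S'}(s,\Pi)/L^{S'}(s+1,\Pi)$ times the local operators at $S'$. On sections supported in the open cell, the latter can be made nonzero at $s=3/2$. So the global operator has a pole there. But the parabolic subgroup is not self associate, and hence there are no poles with $\text{Re}(s)>0$, by \cite[IV.3.12]{M-W}.
\end{proof}

\section{The Theta representation of the cubic cover of $Sp_4$}\label{sp4}
Write the Siegel parabolic subgroup of $Sp_4$ as $GL_2\ltimes U$. Here $U=\{u(X)\}$, the matrix $X$ is symmetric, and $gu(X)g^{-1}=u(gX\,{}^tg)$. Put
$$x_1(r)=u\begin{pmatrix}r&\\&0\end{pmatrix}\qquad x_2(r)=u\begin{pmatrix}0&\\&r\end{pmatrix}\qquad x_0(r)=u\begin{pmatrix}&r\\r&\end{pmatrix}$$
Let $y^+(r)$ and $y^-(r)$ be the upper and lower unipotent matrices of $GL_2$. Let $H_i$ be the root $SL_2$ containing $x_i$, with torus elements $h_i(t)$.

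In the cubic cover, $H_1$ and $H_2$ lift to two commuting copies of $H^{(3)}$. The elements $h_1(t)$ and $h_2(t)$ lie over $\text{diag}(t,1)$ and $\text{diag}(1,t)$, and they are interchanged by the permutation matrix of $GL_2$. We have $h_0(t)=h_1(t)h_2(t)$, so the cocycle of $H_0$ is $(t,u)_3^2$. Put $d(t)=h_1(t)h_2(t)^{-1}$. These elements also multiply according to $(t,u)_3^2$. Let $Q$ be the unipotent radical generated by $y^+$, $x_0$ and $x_1$. It is normalized by $H_2$.

Let $\Theta=\otimes\Theta_\nu$ be the Theta representation of $Sp_4^{(3)}({\bf A})$. It is the residue of the Borel Eisenstein series at the exponent $(2/3,1/3)$. We use the following facts from \cite[Section 3]{F-G1}, \cite{Ga} and \cite{K-P}.
\begin{enumerate}
\item[(i)] The constant term along $Q$ of $\varphi\in\Theta$ transforms under $h_1(t^3)$ by $|t|^4$, and its restriction to $H_2$ lies in $\Theta^{(3)}$.
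\item[(ii)] For $\nu\notin S$, the element $h_1(t^3)h_2(u^3)$ acts on the unnormalized Borel Jacquet module of $\Theta_\nu$ by $|t|^4|u|^2$. The representation $\Theta_\nu$ is not generic, and hence neither is $\Theta$.
\item[(iii)] The coefficient $W_{-1}$ is not zero on the vectors of $\Theta^{(3)}$ which are unramified outside $S$. Indeed, it is a product of local Whittaker functionals, and those outside $S$ do not vanish on $f_0$.
\end{enumerate}
There are $\varphi$, unramified outside $S$, whose Borel constant term does not vanish at the identity. By irreducibility, every vector in (iii) is therefore obtained from such a $\varphi$ as in (i).

For a symmetric matrix $T$, let $\psi_T(u(X))=\psi(\text{tr}\,TX)$. For $b\in F$, let $A_b(\varphi)$ be the Fourier coefficient of $\varphi$ along $U$ attached to $T=\text{diag}(b,-1)$. From now on $T=\text{diag}(a,-1)$, and we identify $SO(T)\subset GL_2$ with $E^1$.

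Conjugation by $\text{diag}(-1,1)$ defines an automorphism $\iota$ of the cover of $E^1$, which induces $t\mapsto t^{-1}$. Since the degree of the cover is odd, each $t$ has a unique lift ${\bf s}(t)$ with $\iota({\bf s}(t))={\bf s}(t)^{-1}$. This holds locally and adelically. Applying $\iota$ to ${\bf s}(t){\bf s}(u)$ shows that the square of the cocycle of ${\bf s}$ is the commutator. In particular, the elements ${\bf s}(t^3)$ are central in the cover of $E^1$, and ${\bf s}(t^3u)={\bf s}(t^3){\bf s}(u)$. By uniqueness, ${\bf s}$ agrees with the splitting over $Sp_4(F)$, and with the splitting over $Sp_4(O_\nu)$ for $\nu\notin S$.

\subsection{The descent}
Let $R$ be the Heisenberg group generated by $y^-$, $x_0$ and $x_2$. It is normalized by $H_1$. Extend $\omega$ to $R$, with central character $x_2(r)\mapsto\psi(r)$, and let $\vartheta_\phi$ be the theta series of $\phi$. As in \cite{F-G1}, for $\xi=\varphi\otimes\phi$ define the genuine function on $H^{(6)}({\bf A})$
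$$D(\xi)(g)=\int\limits_{R(F)\backslash R({\bf A})}\varphi(rg)\vartheta_\phi(rg)dr$$
Put $c(\xi)=\int_{\bf A}\phi(y)\,y^-(y)\varphi\,dy$. The standard unfolding of $\vartheta_\phi$, see \cite{G-R-S}, and a change of variables in $y$, give
\begin{equation}\label{unfold}
W_b(D(\xi))=A_b(c(\xi))\quad(b\in F)\qquad\quad c(h(t)\xi)=|t|^{-1/2}\gamma(t)h_1(t)c(\xi)
\end{equation}

Locally, let $D_\nu$ be the $R$ coinvariants of $\Theta_\nu\otimes\omega$. Let $\nu\notin S$. By the Stone--von Neumann theorem, $c$ identifies the $(V,\psi(b\,\cdot))$ coinvariants of $D_\nu$ with the $(U,\psi_{\text{diag}(b,-1)})$ coinvariants of $\Theta_\nu$. Let $\varphi^0$ be the unramified vector of $\Theta_\nu$, and let $\xi^0=\varphi^0\otimes1_O$. Then $\xi^0$ is $K$ fixed, and $c(\xi^0)=\varphi^0$.

\begin{lemma}\label{fj}
The submodule of $D_\nu$ generated by $\xi^0$ is a quotient of $\Theta_\nu^{(6)}$, by a map which takes $f_0$ to $\xi^0$.
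\end{lemma}
\begin{proof}
The group $y^+$ acts on the coinvariants for $\text{diag}(0,-1)$. It acts trivially, since $\Theta_\nu$ is not generic. So these coinvariants are a quotient of the Jacquet module along $Q$, on which $h_1(t^3)$ acts by $|t|^4$. By \eqref{unfold}, the element $h(t^3)$ acts on the Jacquet module of $D_\nu$ by $\gamma(t^3)|t^3|^{5/6}$. Frobenius reciprocity gives a map from $D_\nu$ to a multiple of $I_6(-1/6)$, whose kernel has zero Jacquet module. This kernel is cuspidal, and hence it is a direct summand. By Lemma \ref{iwa} it has no $K$ fixed vectors. So $\xi^0$ lies in the complement, where it is either zero or the vector $f_0$ in a copy of $I_6(-1/6)$.
\end{proof}

\subsection{The action of the torus}
Let $\nu\notin S$, and denote by $[\varphi]$ the image of $\varphi\in\Theta_\nu$ in the $(U,\psi_T)$ coinvariants. The cover of $E^1(F_\nu)$ acts on this space. In this subsection $G_E$ denotes the factor at $\nu$.

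\begin{proposition}\label{local}
For all nonzero $m\in O$,
\begin{equation}\label{locid}
[h_1(m)\varphi^0]=|m|^{3/2}\sum_{C\overline Ce^3=m}|e|^{-1/2}G_E(C)\,[{\bf s}(C/\overline C)\varphi^0]
\end{equation}
The sum is over pairs of ideals, as in Theorem \ref{main}, and the terms do not depend on the generators. If $\nu$ splits in $E$, then ${\bf s}(t^3)$ acts trivially on the coinvariants for all $t\in E^1(F_\nu)$.
\end{proposition}
\begin{proof}
For a unit $u$ we have $h_1(mu)\varphi^0=(m,u)_3^{-1}h_1(m)\varphi^0$. We will check in each case that
\begin{equation}\label{unit}
\text{replacing $C$ by $C\eta$, where $\eta$ is a unit, multiplies a term by }(C\overline C,\eta\overline\eta)_3^{-1}
\end{equation}
This gives the independence of the generators, and it reduces \eqref{locid} to the case $m=\varpi^k$.

Suppose first that $\nu$ is inert. Then $E^1(F_\nu)\subset GL_2(O)$, so ${\bf s}(t)$ fixes $\varphi^0$. The cubic symbol $(\varpi,\eta)_3$ of $E_\nu$ equals the symbol $(\varpi,\eta\overline\eta)_3$ of $F_\nu$. This gives \eqref{unit}. By the Hasse--Davenport lifting relation, it also gives $G_E(\varpi)=-G(\varpi)^2$. By \eqref{unfold} and Lemma \ref{fj}, the vector $[h_1(t)\varphi^0]$ is the image of the vector $P(t)$ of Corollary \ref{hecke}. The three formulas of that Corollary are now exactly \eqref{locid}.

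Suppose next that $a=\delta^2$ in $F_\nu$, and write $C=(c_1,c_2)$ and $E^1(F_\nu)=F_\nu^*$. The identity to be proved is symmetric in $c_1$ and $c_2$. The matrix
$$g_0=y^+(-1/2\delta)\,y^-(\delta)\in GL_2(O)$$
satisfies $T={}^tg_0T_0g_0$, where $T_0=\left(\begin{smallmatrix}&\delta\\\delta&\end{smallmatrix}\right)$. It conjugates $\text{diag}(-1,1)$ to the permutation matrix multiplied on the left by $\text{diag}(-1/2\delta,-2\delta)$. This element conjugates $d(t)$ to $(2\delta,t)_3d(t)^{-1}$. Hence
\begin{equation}\label{sec}
g_0{\bf s}(t)g_0^{-1}=(2\delta,t)_3\,d(t)
\end{equation}
In particular, ${\bf s}(tu)\varphi^0=(t,u)_3{\bf s}(t)\varphi^0$ for units $u$. Together with $G(cu)=(c,u)_3G(c)$, this gives \eqref{unit}.

Let $\langle\varphi\rangle$ be the image of $\varphi$ in the coinvariants of $Q$, for the character which is $\psi(2\delta r)$ on $x_0(r)$ and is trivial on $y^+$ and $x_1$. The group $x_2^-$ acts on this space, and it acts trivially since $\Theta_\nu$ is not generic. So this is the space of Whittaker coinvariants, for $H_0$, of the Jacquet module $\mathcal J$ along the radical generated by $y^+$, $x_1$ and $x_2^-$. By (ii), conjugated by the Weyl element of $H_2$, the element $d(t^3)$ acts on $\mathcal J$ by $|t|^6$. Also, $h_1(t^3)$ acts on the Jacquet module of $\mathcal J$ by $|t|^4$.

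Exchange the roots $x_2$ and $y^+$, as in \cite{G-R-S}. This shows that
$$\Lambda(\varphi)=\int\limits_{F_\nu}\langle x_2(r)g_0\varphi\rangle dr$$
defines an isomorphism from the $(U,\psi_T)$ coinvariants to the above coinvariants of $Q$. By \eqref{sec},
$$\Lambda({\bf s}(t)\varphi)=(2\delta,t)_3|t|^{-2}d(t)\Lambda(\varphi)$$
Thus ${\bf s}(t^3)$ acts trivially. Denote by ${\bf t}=(2\delta,\varpi)_3q^2d(\varpi)$ the operator which corresponds to ${\bf s}(\varpi)$. Put
$$w_k=\langle h_1(\varpi^k)\varphi^0\rangle\qquad\quad g=\sum_{y\in(O/\varpi)^*}(\varpi,y)_3\psi(y/\varpi)$$
Then $w_k=0$ for $k<0$, and $(\varpi,2\delta)_3\,g=q^{1/2}G(\varpi)$. We write $G=G(\varpi)$.

We first compute $\Lambda(h_1(\varpi^k)\varphi^0)$ in terms of the $w_k$. We have $y^-(\delta)h_1(\varpi^k)=h_1(\varpi^k)y^-(\delta\varpi^k)$, and $y^-(\delta\varpi^k)$ fixes $\varphi^0$. Conjugating $y^+(-1/2\delta)$ to the left across $x_2(r)$ produces the character $\psi(r)$. Hence
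$$\Lambda(h_1(\varpi^k)\varphi^0)=\int\limits_{F_\nu}\langle h_1(\varpi^k)x_2(r)\varphi^0\rangle\psi(r)dr$$
For $|r|>1$, write $x_2(r)=x_2^-(1/r)h_2(r)w_2x_2^-(1/r)$, where $w_2$ is the Weyl element of $H_2$. This replaces $x_2(r)$ by $h_2(r)$. For a unit $y$ we have $h_2(y/\varpi^j)\varphi^0=(\varpi^j,y)_3h_2(\varpi^{-j})\varphi^0$. So the domain $|r|>q$ contributes zero, and
\begin{equation}\label{step1}
\Lambda(h_1(\varpi^k)\varphi^0)=w_k+g\,d(\varpi)w_{k-1}=w_k+q^{-3/2}G\,{\bf t}w_{k-1}
\end{equation}

Next we compute the $w_k$, by applying Lemma \ref{iwa} to $H_0$ acting on $\mathcal J$. Let $f$ be the image of $\varphi^0$ in $\mathcal J$. For $k\ge-1$, the vector $h_1(\varpi^k)f$ lies in $\mathcal J^\flat$. Therefore $w_{k+3}=q^{-4}w_k$ for $k\ge-1$. In particular $w_2=0$. The vectors $h_1(\varpi^2)h_2(\varpi^{-1})f$ and $q^{-4}f^*$ also lie in $\mathcal J^\flat$, and they have the same image in the Jacquet module. Since the cocycle of $H_0$ is $(y,\varpi)_3^2=(\varpi,y)_3$, we deduce that
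$$d(\varpi)w_1=q^{-4}\sum_y(\varpi,y)_3\psi(2\delta y/\varpi)\,w_0=q^{-4}(2\delta,\varpi)_3\,g\,w_0$$
That is, $w_1=q^{-3/2}G\,{\bf t}^{-1}w_0$. Combining this with \eqref{step1}, we obtain
$$\sum_{k\ge0}(q^{3/2}X)^k\Lambda(h_1(\varpi^k)\varphi^0)=\frac{(1+G{\bf t}X)(1+G{\bf t}^{-1}X)}{1-q^{1/2}X^3}\ \Lambda(\varphi^0)$$
Since $\Lambda$ is injective on the coinvariants, this is \eqref{locid}.
\end{proof}

\section{The Whittaker coefficients of the sextic theta function}\label{proof}
In this section we prove Theorem \ref{main}. Let $\mathcal D$ be the space of functions $D(\xi)$, where $\xi$ is arbitrary at $S$ and is equal to $\xi^0$ outside $S$. This space is invariant under $H^{(6)}(F_S)$. Let $\mathcal F$ be the finite dimensional space of functions $\Phi$ on $E^1(F_S)/E^1(F_S)^3$ for which the terms of \eqref{mainid} do not depend on the generators. Call a smooth automorphic function $\theta$ on $H^{(6)}({\bf A})$ \emph{good} if it is unramified outside $S$, and if there is $\Phi\in\mathcal F$ such that for all nonzero $m\in O_S$,
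\begin{equation}\label{good}
\gamma_S(m){\bf N}(m)W_a(h(m)^S\theta)=\sum_{C\overline Ce^3=m}{\bf N}(e)^{1/2}G_E(C)\Phi(C/\overline C)
\end{equation}
By \eqref{dict}, we need to show that all the vectors of $\Theta^{(6)}$ which are unramified outside $S$ are good.

\begin{proposition}\label{descgood}
Every function in $\mathcal D$ is good.
\end{proposition}
\begin{proof}
Consider the set of $t\in E^1({\bf A})$ such that $A_a({\bf s}(t^3)\varphi)=A_a(\varphi)$ for all $\varphi\in\Theta$. This is a closed subgroup, and it contains $E^1(F)$. By Proposition \ref{local}, it contains $E^1(F_\nu)$ for every split $\nu\notin S$. If a character $\chi$ of $E^1({\bf A})$ is trivial on this subgroup, then $x\mapsto\chi(x/\overline x)$ is a Hecke character of $E$ which is trivial at a set of primes of density one. Hence it is trivial, and by Hilbert's Theorem 90 so is $\chi$. Thus the subgroup is all of $E^1({\bf A})$.

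Let $\theta=D(\xi)$ and $\varphi=c(\xi)$. Then $\varphi$ is unramified outside $S$. For $t\in E^1(F_S)$, put $\Phi(t)=A_a({\bf s}(t)^{-1}\varphi)$. By the above, $\Phi$ is invariant under cubes. By \eqref{unfold} and the product formula for $\gamma$, the left hand side of \eqref{good} equals ${\bf N}(m)^{3/2}A_a(h_1(m)^S\varphi)$. Apply Proposition \ref{local} at the places outside $S$, using global generators $C$ and $e$. We obtain
$$\sum_{C\overline Ce^3=m}{\bf N}(e)^{1/2}G_E(C)A_a({\bf s}(C/\overline C)^S\varphi)$$
and the terms do not depend on the generators. Since $A_a$ is invariant under the rational element ${\bf s}(C/\overline C)$, the last factor is $\Phi(C/\overline C)$.
\end{proof}

\begin{proposition}\label{closure}
The space $\mathcal D$ consists of square integrable functions. Its closure in $L^2$ contains all the vectors of $\Theta^{(6)}$ which are unramified outside $S$.
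\end{proposition}
\begin{proof}
By \eqref{unfold}, the constant term of $D(\xi)$ at the identity is $A_0(c(\xi))$. Expand $A_0$ along $y^+$. Since $\Theta$ is not generic, $A_0(\varphi)$ is obtained by applying $W_{-1}$, on $H_2$, to the constant term of $\varphi$ along $Q$. It follows from (i) and \eqref{unfold} that the constant term of $D(\xi)$ lies in $I_6(-1/6)$. Since $D(\xi)$ has uniform moderate growth, it is square integrable.

The vectors $c(\xi)$ are dense among the vectors of $\Theta$ which are unramified outside $S$. So by (iii) we can choose $\theta\in\mathcal D$ with a nonzero constant term. Write $\theta=\theta_1+\theta_2$, where $\theta_2$ is cuspidal and $\theta_1$ is orthogonal to the cusp forms. By Lemma \ref{fj}, the function $\theta_1$ is an eigenfunction of $\mathcal T$ with eigenvalue $q^{1/2}+q^{-1/2}>2$. So it is residual, and its constant term shows that it is a nonzero vector of $\Theta^{(6)}$.

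Let $\Pr$ be the orthogonal projection of $L^2$ to the isotypic component, for the group $H^{(6)}(F_S)$, of $\otimes_{\nu\in S}\Theta_\nu^{(6)}$. Then $\Pr\theta_1=\theta_1$. Let $\pi$ be an irreducible cuspidal representation to which $\Pr\theta_2$ has a nonzero projection. We have $\pi_\nu\cong\Theta_\nu^{(6)}$ for $\nu\in S$ by the definition of $\Pr$, and for $\nu\notin S$ by Lemma \ref{fj}. By Proposition \ref{nocusp} there is no such $\pi$. Hence $\Pr\theta=\theta_1$.

An isotypic projection preserves every closed invariant subspace. So $\theta_1$ lies in the closure of $\mathcal D$. The Proposition follows from the irreducibility of $\otimes_{\nu\in S}\Theta_\nu^{(6)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
As $\Phi$ varies in $\mathcal F$, the right hand sides of \eqref{good} form a finite dimensional space of functions of $m$. Such a space is closed under pointwise limits. Let $\eta$ be a test function on $H^{(6)}(F_S)$, acting by convolution. Since $\mathcal D$ is invariant under this group, Proposition \ref{descgood} shows that $\eta*\theta$ is good for $\theta\in\mathcal D$. On functions which are unramified outside $S$, the functional $\theta\mapsto W_a(h(m)^S(\eta*\theta))$ is continuous for the $L^2$ norm. Therefore $\eta*\theta$ is good for every $\theta$ in the closure of $\mathcal D$.

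By the Dixmier--Malliavin theorem and Proposition \ref{closure}, every smooth vector of $\Theta^{(6)}$ which is unramified outside $S$ is a finite sum of such functions. Hence it is good, and the Theorem follows from \eqref{dict}.
\end{proof}

Proposition \ref{closure} also confirms, up to closure in $L^2$, the expectation of \cite{F-G1} that the sextic theta function can be obtained by descent.

\section{The nonvanishing in every square class}
We prove Theorem \ref{nonzero}. By \eqref{dict}, it is enough to show that $W_a$ is not zero on $\Theta^{(6)}$. We multiply by a quadratic theta series and subtract an Eisenstein series, in the spirit of \cite{Z}.

\begin{lemma}\label{locgen}
At every finite place $\nu$, the map $J_a$ is not zero on $\Theta_\nu^{(6)}$.
\end{lemma}
\begin{proof}
Let $f\in I_6(1/6)$ be supported in the open cell. Apply \eqref{rel} to $Mf(wx(y))=\int f(wx(r)wx(y))dr$, and put $z=-1/r$. Up to the identification of $\sigma_6$ with its Weyl conjugate, this gives
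$$J_a(Mf)=\left(\ \int\limits_{F_\nu}|z|^{-5/6}\gamma(z)^{-1}\sigma_3(h(z))\psi(az)dz\right)J_a(f)$$
The integral stabilizes on large balls. The operators $\sigma_3(h(z))$, for $z\in F_\nu^*/F_\nu^{*3}$, are linearly independent. So if the operator in parentheses were zero, then the scalar $\int|z|^{-5/6}\gamma(z)^{-1}\psi(az)dz$ would be zero. This scalar plays the same role for the principal series of $H^{(2)}$ induced from $\gamma|\cdot|^{1/6}$. That representation is irreducible, its intertwining operator is an isomorphism, and so the scalar is not zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonzero}]
Suppose that $W_a$ vanishes on $\Theta^{(6)}$. Then so does $W_{ay^2}$ for all $y\in F^*$. Let $\omega_a$ be the Weil representation attached to $\psi(a\,\cdot)$, and let $\vartheta$ be the theta series of a vector $\phi$ of $\omega_a$. Put $\chi_a=(a,\cdot)_2$. For $\theta\in\Theta^{(6)}$, the product $B=\theta\overline\vartheta$ is a genuine function on $H^{(3)}({\bf A})$. By our assumption, its constant term is just
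$$f(g)=\theta_V(g)\,\overline{\omega_a(g)\phi(0)}$$
where $\theta_V$ is the constant term of $\theta$. This function lies in the twist of $I_3(1/3)$ by $\chi_a$.

We choose factorizable data such that $Mf_\nu\ne0$ at every place. This is automatic at the unramified places. It is also automatic at the complex places, where $M$ is injective. At the remaining places, the formula $\omega_a(wx(r))\phi(0)=\text{const}\int\psi(ary^2)\phi(y)dy$ gives
$$Mf_\nu(1)=\text{const}\int J_{ay^2}(\theta_\nu)\overline{\phi_\nu(y)}dy$$
By Lemma \ref{locgen}, this is not zero for suitable $\theta_\nu$ and for $\phi_\nu$ supported near one.

Extend $f$ to a flat section $f_s$. Let $E_{-1}$ and $E_0$ be the residue and the next Laurent coefficient of its Eisenstein series at $s=1/3$. The unramified part of $Mf_s$ is a partial product for $L(3s,\chi_a)/L(3s+1,\chi_a)$. Hence, if $a$ is a square, then $E_{-1}\ne0$. If $a$ is not a square, then $E_{-1}=0$ and $Mf\ne0$, because $L(1,\chi_a)\ne0$. In both cases the constant term of $B-E_0$ involves only $|t|^{2/3}$ and $|t|^{2/3}\log|t|$. So $B-E_0$ is square integrable.

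Take $\mathcal T$ at an unramified place where $\chi_a$ is trivial, and put $\lambda(s)=q^{3s}+q^{-3s}$ and $\lambda=\lambda(1/3)$. The function $(\mathcal T-\lambda)B$ is cuspidal, and $(\mathcal T-\lambda)E_0=\lambda'(1/3)E_{-1}$. Pair $(\mathcal T-\lambda)(B-E_0)$ with $E_{-1}$. Since $\mathcal T$ is self adjoint and $\mathcal TE_{-1}=\lambda E_{-1}$, we get $\lambda'(1/3)\|E_{-1}\|^2=0$. So $E_{-1}=0$, and $a$ is not a square.

The part of $B-E_0$ orthogonal to the cusp forms is now an eigenfunction of $\mathcal T$ with eigenvalue $\lambda>2$. Hence it lies in $\Theta^{(3)}$. But its constant term is $-Mf\ne0$, on which $h(t^3)$ acts by $\chi_a(t)|t|^2$ rather than by $|t|^2$. This contradiction proves the Theorem.
\end{proof}

\end{document}
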